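\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Thickened expanders]{Thickened expanders are\\ almost linear witnesses for treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A grid minor certifies that a graph has large treewidth, but it may certify less than the square root of the true value. We give an explicit family of minors that loses almost nothing. An \emph{$s$-thickening} of a subcubic graph is obtained by replacing each vertex by a $3s\times3s$ grid and each edge by $s$ parallel edges. We prove that for every graph $G$ of treewidth $k$ there are $m$ and $s$ with $ms\geq k^{1-o(1)}$ such that every $s$-thickening of every $m$-vertex subcubic graph is a minor of $G$. A thickened expander has treewidth $\Omega(ms)$, so these minors determine treewidth up to a factor of $k^{o(1)}$. One consequence is that treewidth $g^{2+o(1)}$ forces a $g\times g$ grid minor, where the exponent $2$ is optimal.
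\end{abstract}

\maketitle

\section{Introduction}

The Grid Theorem of Robertson and Seymour \cite{RS5} says that treewidth is large exactly when there is a large grid minor. Reed and Wood \cite{RW} obtained a polynomial bound for a weaker witness, the grid-like-minor, and Chekuri and Chuzhoy \cite{CC16} obtained one for the grid itself. Chuzhoy and Tan \cite{CT} lowered the exponent to $9$. The best bound that we know of is the following.

\begin{theorem}[Hajiaghayi \cite{Haj}]
Treewidth $g^6\polylog g$ forces a $g\times g$ grid minor.
\end{theorem}

No further improvement can make the grid an accurate witness, since treewidth $\Omega(g^2\log g)$ is necessary \cite{RST}. Accurate witnesses are known at two extremes. A graph that excludes a fixed minor has a grid minor of side proportional to its treewidth \cite{DH,GSTW}. An $n$-vertex expander of bounded degree has every graph of size $O(n/\log n)$ as a minor \cite{CN}. We show that one family interpolating between these extremes accounts for the treewidth of every graph.

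Let $H$ be a subcubic graph. For each vertex of $H$ take a $3s\times3s$ grid, divide its top row into three \emph{blocks} of $s$ consecutive vertices, and assign the incident edges to distinct blocks. For each edge of $H$ and each $i\leq s$, join the $i$-th vertex of one of its two blocks to the $(s+1-i)$-th vertex of the other. Any graph so obtained is an \emph{$s$-thickening} of $H$. Our main result is as follows.

\begin{theorem}\label{main}
Let $\varepsilon>0$ and let $k$ be sufficiently large. For every graph $G$ of treewidth $k$ there are positive integers $m$ and $s$ with $ms\geq k^{1-\varepsilon}$ such that every $s$-thickening of every subcubic graph with at most $m$ vertices is a minor of $G$. Conversely, a graph with all these minors has treewidth $\Omega(ms)$.
\end{theorem}

The price of this accuracy is that the witness has two parameters. Both are needed: a planar graph forces $m\leq5$, while a cubic expander forces $s=O(k^{\varepsilon})$. In return, a lower bound for any minor-monotone parameter in terms of treewidth need only be checked on thickenings. Here are three examples.

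\begin{corollary}\label{cor}
Let $G$ have treewidth $k$. Let $g$ be the side of its largest grid minor and $t$ the order of its largest complete minor. Then
\begin{enumerate}
\item[(a)] $k\leq g^{2+o(1)}$;
\item[(b)] $k\leq(gt)^{1+o(1)}$;
\item[(c)] for every $r\geq1$, $G$ has $\lfloor k^{1-o(1)}/r\rfloor$ disjoint subgraphs of treewidth at least $r$.
\end{enumerate}
\end{corollary}

Part (a) gives the exponent predicted by Robertson, Seymour and Thomas \cite{RST}. Part (c) is a conjecture of Chekuri and Chuzhoy \cite{CC13}, with $k^{o(1)}$ in place of $\polylog k$.

The proof first finds many disjoint grids, each joined by many paths to each of several well-linked sets. We call this a book; it is a thick relative of the crossbar of Chuzhoy and Tan \cite{CT}. Books are built by induction from books in smaller clusters, which come from a potential function argument of the kind used by Chekuri and Chuzhoy \cite{CC13,CC16}. Paths between two grids arrive in an arbitrary order, so we also need to untangle them. This can be done up to a bounded number of twists, and the twists can be made to cancel.

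\section{Background}

Graphs are finite, logarithms are binary, and $[n]:=\{1,\dots,n\}$. We omit floors and ceilings on quantities that tend to infinity. A \emph{linkage} is a set of disjoint paths. A set $Z$ is \emph{well-linked} in $G$ if any two subsets of $Z$ of the same size $t$, not necessarily disjoint, are joined by $t$ disjoint paths. The \emph{elementary $g$-wall} is obtained from the $g\times g$ grid by splitting each vertex into two adjacent vertices, the first taking the north and west edges and the second the south and east edges. A \emph{$g$-wall} is a subdivision of it.

A \emph{tangle of order $t$} selects a \emph{small} side of each separation of order less than $t$, so that no three small sides cover the graph and no small side contains every vertex. The \emph{rank} of a vertex set is the least order of a separation whose small side contains it, or $t$ if there is none.

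\begin{theorem}[Robertson and Seymour \cite{RS10}]\label{tangle}
This is the rank function of a matroid of rank $t$. A graph of treewidth $k\geq2$ has a tangle of order at least $2k/3$.
\end{theorem}

By Menger's Theorem, the independent sets of this matroid are well-linked.

\begin{theorem}[Chekuri and Chuzhoy \cite{CC15}]\label{sparse}
A graph of treewidth $k$ has a subcubic minor with $O(k^4)$ vertices and treewidth at least $k/\polylog k$.
\end{theorem}

\begin{theorem}\label{linear}
A graph with no $g\times g$ grid minor has treewidth $O(g)$ if it is planar \cite{RST}, and treewidth $O(t^2g+t^{2304})$ if it has no $K_t$-minor \cite{GSTW}.
\end{theorem}

A graph is an \emph{$\alpha$-expander} if at least $\alpha|S|$ edges leave each set $S$ of at most half the vertices. A stronger form of the next result was found independently by Krivelevich and Nenadov (see \cite{CN}).

\begin{theorem}[Chuzhoy and Nimavat \cite{CN}]\label{expander}
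For some constant $c$ and all $0<\alpha<1$, an $n$-vertex $\alpha$-expander of maximum degree at most $\Delta$ has as a minor every graph with at most $(\alpha/\Delta)^c\,n/(c\log n)$ vertices and edges in total.
\end{theorem}

Given a sequence of matchings, the \emph{lazy walk} at step $i$ crosses the incident edge of the $i$-th matching, if there is one, with probability $\frac12$.

\begin{theorem}[Khandekar, Rao and Vazirani \cite{KRV}]\label{krv}
For even $n$, one can adaptively choose $O(\log^2n)$ bisections of $[n]$ so that, whichever perfect matchings across them are returned, the lazy walk goes from each $i$ to each $j$ with probability at least $1/(2n)$.
\end{theorem}

We also use the fact, due to Birkhoff, that a doubly stochastic $t\times t$ matrix has a permutation all of whose entries are at least $1/t^2$.

\section{Main Proofs}

We begin with the tools. Lemmas \ref{coarse}, \ref{seam} and \ref{subgrid} are proved in the following three sections.

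A \emph{thick model} of a graph $\Gamma$, of \emph{thickness} $\tau$, consists of disjoint subgraphs $X_x$ for $x\in V(\Gamma)$, a well-linked set $Z_x$ in each $X_x$, and for each edge $xy$ a \emph{link} of $\tau$ edges between $Z_x$ and $Z_y$. The ends of all the links are distinct, and they fill at most half of each $Z_x$. Vertices of $\Gamma$ are called \emph{nodes}. A node $x$ \emph{holds} the vertices of $Z_x$ that are not ends of links. For a connected set $U$ of nodes, $G[U]$ is the union of the $X_x$ with $x\in U$ and the links between them. A vertex of $\bigcup_{x\in U}Z_x$ is \emph{free} in $U$ if it is not an end of one of these links.

\begin{lemma}\label{link}
Let $U$ be a connected set of nodes.
\begin{enumerate}
\item[(a)] A set of free vertices is well-linked in $G[U]$ if all but at most $\tau$ of them lie in one $Z_x$.
\item[(b)] Take $c$ links leaving $U$, and $c$ disjoint sets of $\sigma\leq\tau/(2c)$ free vertices that are not ends of these links. Then the sets can be assigned to distinct links so that one linkage in $G[U]$ joins $\sigma/c^2$ vertices of each set to ends of its link.
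\end{enumerate}
\end{lemma}

\begin{proof}
(a) Root a spanning tree of $U$ at $x$. Given equally many sources and sinks, send across each tree edge the surplus of the subtree below it, which is at most $\tau$ in absolute value. Join up these edges using the well-linked set of each node. (b) Link the union of the sets to $\sigma$ ends of each link, and apply Birkhoff's Theorem.
\end{proof}

\begin{lemma}\label{coarse}
There is an absolute constant $a_0$, and for each $a$ there is $a'\geq a+a_0$, such that the following holds for large $q$. Let $G$ be a subcubic graph with $n\leq2^{q/100}$ vertices and a well-linked set $Z$ of size $w\geq q^{a'}$. Fix at most $q$ disjoint subsets of $Z$, called \emph{classes}, with sizes between $q^{a'}$ and $w/q^{a'}$. Let $L\geq100$, $R\geq3$ and $N\geq1$ be at most $q^a$, and let $b:=w/L$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some subgraph $X$ with at most $n/N$ vertices has a well-linked set of size at least $b/(Rq^{a_0})$. A linkage joins a fraction $q^{-a_0}$ of each class to this set, and meets $X$ only in its last vertices.
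\item[(ii)] There is a thick model $X_0,\dots,X_q$ of $K_{q+1}$, of thickness $b/q^{a_0}$, in which node $0$ holds a fraction $q^{-a_0}$ of each class. Moreover, for some positive integer $u\leq b/R$, there are at least $b/(uq^{a_0})$ further disjoint connected subgraphs $Y$, each joined by $u$ edges to each of $X_1,\dots,X_q$. The ends of all these edges in $X_i$ are distinct and held by node $i$. Unless $u=1$, their ends in each $Y$ are distinct and well-linked in $Y$.
\item[(iii)] There is a thick model of a connected graph $\Gamma$ with at most $N$ nodes, of thickness $w/q^{a'}$. For each class, some node holds a fraction $q^{-a'}$ of it. Every node has $b/(Rq^{a_0})\leq|Z_x|\leq b$, and every tree-decomposition of $\Gamma$ has a bag with $\sum|Z_x|\geq w/q^{a_0}$.
\end{enumerate}
\end{lemma}

In (iii), the unions of two consecutive layers of a breadth-first search form a tree-decomposition. So some layer has $\sum|Z_x|\geq w/(2q^{a_0})$.

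A \emph{seam} of size $w$ consists of a left and a right half-plane, with $w$ disjoint edges joining their boundaries in an arbitrary order. A \emph{routing} is a set of disjoint curves in this space from the far left to the far right. A curve may pass back and forth through many edges. The routing \emph{realises} the permutation that takes the order of the curves at the far left to their order at the far right. Order $[d_1]\times\dots\times[d_J]$ lexicographically. A \emph{digit reversal of depth $J$} is a permutation of this set that applies $i\mapsto d_j+1-i$ in some of the coordinates $j$ and fixes the others.

\begin{lemma}\label{seam}
For each $\varepsilon>0$ there is $J$ such that, for every large $w$, there is $\ell$ with $\ell^J\geq w^{1-\varepsilon}$ for which every seam of size $w$ realises a digit reversal of $[\ell]^J$.
\end{lemma}

We use this as follows. Suppose that a linkage of size $w$ joins an interval of the top row of one grid minor to an interval of the top row of another. This is a seam. In each half-plane a routing consists of non-crossing arcs and $\ell^J$ rays. Copy the arcs into the top $w/2$ rows of the grid, and let the rays run down their columns. The digit reversals of $[\ell]^J$ form a group $\mathbb Z_2^J$, which contains the complete reversal $\iota$. The \emph{label} of the seam is $\iota$ plus the digit reversal realised. Joining two families of rays inside a grid by nested paths applies $\iota$. Hence:
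\begin{equation}\label{zero}
\text{\emph{a chain of seams whose labels sum to zero acts as an order-reversing matching.}}
\end{equation}
Such a matching is exactly what an edge of a thickening requires.

\begin{lemma}\label{subgrid}
Fix $\varepsilon,\delta>0$ and $J$, and let $g$ be large.
\begin{enumerate}
\item[(a)] Given any $\delta g^2$ vertices of the $g\times g$ grid, the grid contains a subdivided $g^{1-\varepsilon}\times g^{1-\varepsilon}$ grid whose branch vertices are among them and in which every edge is subdivided.
\item[(b)] If the edges of the $g\times g$ grid are labelled by $\mathbb Z_2^J$, then it contains a $g^{1-\varepsilon}$-wall in which every path between two vertices of degree $3$ has sum zero.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{wall}
Let $s\geq4$. Take an $s$-thickening of the elementary $g$-wall in which the three blocks at each vertex follow its three directions in clockwise order. It has a grid minor of side $g\lfloor s/4\rfloor$ in which each branch set of the top row meets an unused north block.
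\end{lemma}

\begin{proof}
Let $t:=\lfloor s/4\rfloor$. Select $t$ strands in each compass direction, and $2t$ between the two halves of each split vertex. The grid of the first half contains a $t\times t$ grid whose four sides are joined, in cyclic order, to its $4t$ selected vertices. The grid of the second half passes $t$ strands east and $t$ strands south. The small grids fit together side to side.
\end{proof}

Let $h\geq4$ and let $A_1,\dots,A_h$ be disjoint vertex sets, called \emph{roots}. An \emph{$(m,s)$-book} consists of $m$ \emph{tiles}, each with $h$ \emph{legs}. For $s\geq2$, a tile is a model of an $hs\times hs$ grid minor whose top row is divided into $h$ blocks of size $s$, assigned to the roots in any order. Its $i$-th leg consists of $s$ paths to $A_i$, one from each branch set of the corresponding block. For $s=1$, a tile is any connected subgraph and each leg is one path from it. Tiles and paths are disjoint, except that each path starts in its own tile. The \emph{value} of the book is $ms$.

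We may decrease $m$, $s$ or $h$ by deleting and contracting. So a book of value at least $x\geq1$ can be \emph{trimmed} to value between $x$ and $2x$. We can also \emph{combine} disjoint books whose parameters $s$ are at most $w$: round each $s$ down to a power of $2$ and keep the best power. This loses a factor $O(\log w)$ of the total value.

\begin{theorem}\label{book}
For each $\theta\in(0,\frac1{10})$ there is $C$ with the following property. Let $G$ be an $n$-vertex subcubic graph with a well-linked set $Z$ of size $w$. Let $h\geq4$, and let $A_1,\dots,A_h$ be disjoint subsets of $Z$, each of size at least $\min\{w^{1-\theta/2},w/h\}$. Then $G$ has a book with these roots and value at least
\[v(w,n):=\frac{w^{1-\theta}}{h^Cn^{\theta}}.\]
\end{theorem}

\begin{proof}
We use induction on $n$. Write $v:=v(w,n)$ and suppose there is no such book. If $v\leq1$ then the component containing $Z$ is a $(1,1)$-book. So $w>h^C$ and $n<w^{1/\theta}$, and we may assume that each root has size $\rho:=w^{1-\theta/2}$.

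We shall apply Lemma \ref{coarse} twice, with $q=q_1$ and then $q=q_2$. Each time, $L$ and $R$ are at most powers of $q$ with exponents depending only on $\theta$, and $N:=(q^{a_0+2}LR)^{2/\theta}$. Let $a$ bound all these exponents, and put
\[q_2:=w^{\theta/(100a')},\qquad q_1:=q_2^{1/(10a')}.\]
By taking $C$ large, we make $q_1$ exceed any fixed power of $h\log n$ and any constant depending on $\theta$. Every thick model below has thickness at least $w^{1-\theta/10}$, which is ample for each use of Lemma \ref{link}.

Outcome (i) will not occur. In both applications the well-linked set has size at least $w/q$, and the classes include subsets of $A_1,\dots,A_h$ of size at least $\rho/q$. Let $Q:=N^{\theta}$. In outcome (i), $X$ has a well-linked set of size $w/Q$ containing $(w/Q)^{1-\theta/2}\leq\rho/q^{a_0+1}$ ends of paths from each root. Induction gives a book of value $v(w/Q,n/N)\geq v$ in $X$, and its legs extend to the roots.

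\step{Step 1: centres and a hub.}
Apply Lemma \ref{coarse} to $G$, with the roots as classes, $q=q_1$, $L^\theta=q^{a_0+2}$ and $R^\theta=Lq^{a_0+2}$.

Suppose (ii) holds. In each $Y$, take as roots the ends of the edges to $X_1,\dots,X_h$. By induction, or trivially if $u=1$, there is a book in $Y$ of value at least $v(u,n)$. Since $u\leq w/R$, these values sum to at least $vR^\theta/(Lq^{a_0})=q^2v$. Combine the books and trim the value to between $v$ and $2v$. By Lemma \ref{link}(b), each root sends $2v$ paths through $X_0$ to its own one of $X_1,\dots,X_h$. There we link them to the legs, a contradiction.

So (iii) holds. Run a breadth-first search from the node holding the retained part of $A_1$, and take a layer with $\sum|Z_x|\geq w/(2q^{a_0})$. It is not the first layer, as $|Z_x|\leq w/L$. The \emph{hub} consists of the earlier layers, together with a shortest path to the starting node from each node holding the retained part of another root. It uses fewer than $h$ nodes of the chosen layer. The other nodes of that layer are the \emph{centres}. They satisfy
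\begin{equation}\label{centres}
\sum_{x\text{ a centre}}v(|Z_x|,n)\geq\frac{vL^\theta}{4q^{a_0}}=\frac{q_1^2v}{4}.
\end{equation}
For each centre $x$ choose a link to the hub. Among its ends in the hub, choose disjoint sets $B_{x,1},\dots,B_{x,h}$ of size $w^{1-\theta/4}$. Call these the \emph{big} classes, and call the retained parts of the roots the \emph{small} classes. There are $c\leq q_2^{1/4}$ classes in all. By Lemma \ref{link}(a), they lie in a well-linked set of size $w/q_2$ in the graph of the hub.

Apply Lemma \ref{coarse} to that graph and these classes, with $q=q_2$, $R=3$ and $L^\theta=q^{4a_0+3000}$. From now on, nodes and links belong to the resulting model.

\step{Step 2: a large complete minor.}
Suppose that (ii) holds, or that (iii) holds and $\Gamma$ has a $K_q$-minor. Then there is a connected set $U$ containing the nodes that hold the classes, and there are $q/2$ further disjoint connected sets, called \emph{branches}, adjacent to $U$ and to each other. To see this in case (iii), take a shortest path from each of these $c$ nodes to the minor, and let $U$ consist of these paths and the branch sets that they reach.

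Shrink the retained big classes to a common size $\sigma\geq w^{1-\theta/3}$, and the small ones to a common size $\rho'$ with $w^{1-2\theta/3}\leq\rho'\leq\rho$. Let $r:=4hc$. Take a linkage $\mathcal P$ in $G[U]$ from the big classes to the links of $r$ branches, with equally many paths to each. A branch receives at most $\sigma/(4h)$ paths.

Now link the small classes to last vertices of $\mathcal P$, using as few edges outside $\mathcal P$ as possible. This is the rerouting argument of Conforti, Hassin and Ravi \cite{CHR}: if a path of $\mathcal P$ meets the new linkage then its last vertex is used, since otherwise we could divert along it from the last meeting point. So at most $h\rho'\leq\sigma/4$ paths of $\mathcal P$ are met, and we discard them. Each small class sends $\rho'/r$ paths to a single branch. Let $U'$ be the union of these at most $h$ branches, and discard the at most $\sigma/4$ paths of $\mathcal P$ that lead to $U'$.

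Each big class keeps $\sigma/2$ paths. At least $\sigma/4$ of them go to branches that receive at least $\sigma/(4r)$ paths from this class. By Hall's Theorem, the big classes can be given distinct branches, each receiving at least $\sigma/(4r)\geq\rho$ paths from its class. By Lemma \ref{link}(b) in $U'$, the small classes reach $h$ unused branches, one each, with at least $2v$ paths.

Let $T_i$ be the union of the branches reached from $A_i$ and from the sets $B_{x,i}$. The sets $T_i$ are disjoint and connected. Apply induction in each centre, taking as $i$-th root the ends of its link that lead to $T_i$. By \eqref{centres} these books combine to a value of at least $v$. After trimming, we link the $i$-th legs to $A_i$ inside $G[T_i]$, a contradiction.

\step{Step 3: a grid of cells.}
So (iii) holds and $\Gamma$ has no $K_q$-minor. Its treewidth is at least $L/q^{a_0}-1$. By Theorem \ref{linear}, it has a grid minor of side $g:=L/q^{a_0+3}$. Call the branch sets \emph{cells}, and fix a link for each pair of neighbouring cells. We no longer need the centres or the big classes. Put
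\[p:=\frac{v}{L^{1-\theta}q^{a_0+2}},\qquad g_0:=\frac{L^{1-\theta/4}}{q^{a_0+4}},\qquad\text{so that}\quad g_0p\geq q^3v.\]
We record three observations.

(A) Let $W$ be a subdivided grid or wall of cells, of order at least $g^{1-\theta/4}$. Take a shortest path in $\Gamma$ to the cells of $W$ from each node holding a small class. These paths reach at most $h$ cells. So the interior of $W$ contains a subgrid or subwall of order $g_0$ that they avoid. The other cells of $W$ and the paths form a connected set $U$ that holds the small classes.

(B) Let $s:=\lceil v\rceil$. For such a set $U$, there is no grid minor of side $h^2s$ outside $G[U]$ whose top row is joined to free vertices of $U$ by a linkage otherwise avoiding the minor and $G[U]$. Indeed, we could link these vertices to $hs$ vertices of each small class. Scan the top row from the left. Give the first root to collect $s$ paths the interval scanned so far, and repeat with the other roots. Each root gets its own interval, so we would have a $(1,s)$-book.

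(C) Take any nonempty connected union of cells, and $h$ disjoint sets of $\rho$ ends of links leaving it. By Lemma \ref{link}(a) they lie in a well-linked set of size between $w/(6Lq^{a_0+1})$ and $w$. By induction, they are the roots of a book of value at least $p$ in this union.

If $p\leq q$ then $g_0\geq h^2\lceil v\rceil$, and contracting the cells of the subgrid in (A) contradicts (B). So $p>q$.

Apply (C) to each interior cell, with at least one root on each of its four links. Select one root on each link. The cell is \emph{flat} if its book has one tile and the north and south blocks alternate with the east and west blocks along the top row. Otherwise it is a \emph{crossing}. A crossing contains $p/3$ north--south paths and $p/3$ east--west paths, all disjoint. If there is one tile, these are non-crossing paths in it. If there are several, use at least a third of the tiles for each direction. By Lemma \ref{subgrid}(a) there is a subdivided grid $W$ of cells, of order $g^{1-\theta/10}$, with every edge subdivided, whose branch cells are all crossings or all flat.

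\step{Step 4: crossings.}
Apply (A) to $W$, and let $t:=\lfloor(g_0-1)/h\rfloor$. In the subgrid use rows $1,\dots,th+1$ and columns $0,\dots,th$. For $j\in[t]$, let $S_j$ be the part of column $0$ from row $(j-1)h+1$ to row $jh$. For $i\in[h]$, let $T_i$ be the part of the last row from column $(i-1)t+1$ to column $it$. Route $S_j$ to $T_i$ along row $(j-1)h+i$ and then down column $(i-1)t+j$. Two routes meet only at a branch cell, where both go straight on. By Lemma \ref{link}(a) in the stretches between such cells, all the routes can simultaneously carry any $p/3$ paths.

Apply (C) to each $S_j$, with roots at the starts of its routes, and trim to value between $p/6$ and $p/3$. Since $tp/6\geq qv$, these books combine to a value of at least $v$. The routes take their legs to $T_1,\dots,T_h$. By Lemma \ref{link}(b) in $U$, each small class reaches its own $T_i$ with $2v$ paths. This gives the book, a contradiction.

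\step{Step 5: flat cells.}
Reduce each tile to $s=\lceil p\rceil$, and reflect it if necessary so that its four selected blocks are in clockwise order. For each edge of $W$, link the two legs through the subdividing cells. This gives a seam. Apply Lemma \ref{seam} with $\varepsilon=\theta/(100a')$, so that $\ell^J\geq p/q$, and label the edge accordingly. Lemma \ref{subgrid}(b) gives a wall of order $g^{1-\theta/4}$ with zero sums, and (A) gives a subwall of order $g_0$.

At each vertex of degree $2$, join the rays by nested paths. At each vertex of degree $3$, keep a grid below the rays. By \eqref{zero}, this is an $\ell^J$-thickening of the elementary $g_0$-wall, and its blocks follow the plane drawing. Lemma \ref{wall} gives a grid minor of side at least $g_0p/(8q)\geq h^2\lceil v\rceil$. The unused north legs join its top row to $U$. This contradicts (B), and completes the proof.
\end{proof}

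We now turn a book into thickenings. The entropy argument below is adapted from Khandekar, Khot, Orecchia and Vishnoi \cite{KKOV}.

\begin{proof}[Proof of the first part of Theorem \ref{main}]
Let $\theta>0$ be small. We find $m$ and $s$ with $ms\geq k^{1-O(\theta)}$, where the implied constant is absolute.

\step{Pages.}
Among the subgraphs $G'$ of the minor given by Theorem \ref{sparse}, and the well-linked sets $Z$ in $G'$, maximise $|Z|/|V(G')|^\theta$. By Theorem \ref{tangle}, $|Z|\geq k^{1-5\theta}$. Apply Lemma \ref{coarse} with no classes, $L=q^{a_0+2}$, $R=3$, $N^\theta=q^{2a_0+3}$ and $q^{a'}=k^\theta$. Maximality excludes (i). Put $h:=\lceil\log^2k\rceil$. In (ii), and in (iii) by breadth-first search, some connected set $U$ of nodes is adjacent to $h$ other nodes. Call these nodes \emph{pages}.

Take as roots a fraction $1/h$ of the ends in $U$ of one link to each page. By Lemma \ref{link}(a) and Theorem \ref{book}, $G[U]$ has an $(m,s)$-book of value $k^{1-O(\theta)}$. Any two equally large sets of paths in the $i$-th legs can be linked through page $i$.

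Let $\Lambda:=k^\theta$. If $m\leq\Lambda$, then one tile proves the theorem with parameters $1$ and $s$. So assume $m>\Lambda$. Whenever $s\leq\Lambda^2$, reduce $s$ to $1$. Take $J$ from Lemma \ref{seam} with $\varepsilon=\theta$.

\step{One round.}
Given disjoint sets $A,B$ of tiles with $|A|=|B|=\Omega(m)$, link their legs through an unused page. A pair of tiles is \emph{heavy} if at least $s/\Lambda$ of the paths join them.

Suppose that at least half the paths join heavy pairs, as they do when $s=1$. By K\H{o}nig's Theorem, there is a matching of $|A|/2$ heavy pairs. Keep $\lceil s/\Lambda\rceil$ paths for each pair and label this seam, using label $0$ if $s=1$. The round \emph{returns} a matching of at least $|A|/2^{J+1}$ pairs with a common label.

Otherwise we \emph{refine} the book. Let $h'$ be the number of unused pages, which will always be at least $h/2$. A third of the tiles in $A$ have $s/4$ paths in pairs that are not heavy. In each such tile, divide these paths, in order along the top row, into groups of size $s/\sqrt\Lambda$. The columns spanned by $h'$ consecutive groups form a new tile. Colour each tile of $B$ by a uniformly random unused page. In the $i$-th group of a new tile, keep the paths that end at a tile of the $i$-th colour. By Chernoff's bound, with positive probability every group keeps $s':=s/(2h'\sqrt\Lambda)$ paths. Each tile of $B$ forwards its paths to the page of its colour. We obtain a book on the unused pages, with parameter $s'$ and value $\Omega(ms/h^2)$, and we start again.

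As $s\leq k$, there are at most $2/\theta$ refinements, and the value remains $k^{1-O(\theta)}$. We show next that $O(\log k)$ rounds without a refinement suffice, so the pages do not run out.

\step{An expander.}
Split the tiles into two halves, and always take $A$ from the first and $B$ from the second. Let $F_t$ be the bipartite graph formed by the returned matchings with label $t$. Let $\eta:=2^{-2^J}$, and let $\kappa>0$ be sufficiently small in terms of $J$. We stop when some $F_t$ contains a $(\kappa/\log m)$-expander on at least $\kappa m$ vertices.

Until then, splitting repeatedly along sparse cuts partitions each $F_t$ into pieces of fewer than $\kappa m$ vertices, with at most $\kappa m$ edges between pieces. Colour all these pieces red or blue at random. By Chebyshev's inequality, we can choose $A$ and $B$ of size $\eta m/4$ so that, for every $t$, the tiles in $A$ are red and those in $B$ are blue. Suppose the round returns label $t$.

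For a tile $x$, let $P_x$ be the distribution of the starting point of the lazy walk on the earlier matchings of $F_t$, given a uniform start and given that it ends at $x$. At most $\kappa m$ earlier edges join different colours. So for all but $4\kappa m$ tiles $x$, the colour of $x$ has probability at least $\frac34$ under $P_x$. Hence $\Omega(m)$ new edges $xy$ have $P_x$ and $P_y$ at total variation distance at least $\frac12$. The new matching replaces both by their average. By Pinsker's inequality, the sum of the entropies of the $P_x$ grows by $\Omega(m)$. This sum is at most $m\log m$, so we stop after $O(\log m)$ rounds.

By Theorem \ref{expander}, the final $F_t$ has every graph of size $m/\polylog k$ as a minor. If $s=1$ then $F_t$ is a minor of $G$ and we are done, since a $1$-thickening of $H$ has size $O(|V(H)|)$.

\step{Cancelling the labels.}
Otherwise, take $2m'$ disjoint copies of $K_{1,3}$, attach their leaves to the inputs of a Bene\v{s} network \cite{Ben}, and join its outputs in pairs. With each switch drawn as a $K_{2,2}$, this is a subcubic graph of size $O(m'\log m')$ in which every matching of the leaves is realised by disjoint paths. For some $m'=m/\polylog k$, it has a subdivision in $F_t$.

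Some $m'$ of the stars have their centres in the same half of the tiles. Paths in $F_t$ between these centres have even length, so their labels sum to zero. We can join the three blocks at each of these centres to blocks at the others in any prescribed way. By \eqref{zero}, $G$ has every $\ell^J$-thickening of every subcubic graph on at most $m'$ vertices as a minor. Finally, $m'\ell^J\geq m'(s/\Lambda)^{1-\theta}\geq k^{1-O(\theta)}$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
For bounded $m$, use one grid. Otherwise thicken a cubic expander on $\Omega(m)$ vertices. Each top row is well-linked in its grid. So, given a cut with $e$ edges, moving each grid to the side containing most of its top row moves at most $e$ top vertices and leaves at most $2e$ cut edges. Hence every balanced cut of the top vertices has $\Omega(ms)$ edges. The maximum degree is $4$, so the treewidth is $\Omega(ms)$.
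\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $m$ and $s$ from Theorem \ref{main}. Every graph is a minor of its thickenings. With Lemma \ref{wall}, this gives $g=\Omega(s\sqrt m)$. Also $t\geq\lfloor\sqrt m\rfloor$, since $K_j$ is a minor of a subcubic graph on at most $j^2$ vertices. This proves (a) and (b). For (c), if $r\leq s$ then each of the $m$ grids contains $\Omega(s/r)$ disjoint grids of side $r+1$. If $r>s$, thicken a disjoint union of expanders on $\Theta(r/s)$ vertices each.
\end{proof}

\section{Thick Models}

This section proves Lemma \ref{coarse}. Let $X$ be a subcubic graph with a multiset $T$ of \emph{terminals}, at most four at each vertex. Call $(X,T)$ \emph{$\mu$-cohesive}, where $\mu\geq1$, if every cut with $e$ edges has a side with at most $\mu e$ terminals. If we attach disjoint paths at distinct terminal vertices and make their far ends terminals too, the result is $3\mu$-cohesive.

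\begin{lemma}\label{matroid}
Let $(X,T)$ be $\mu$-cohesive and $(X_0,T_0)$ be $\mu_0$-cohesive, where $X_0\subseteq X$, $\emptyset\neq T_0\subseteq T$ and $\mu_0\leq\mu$. There is a matroid on $V(X)$ of rank $\lceil|T_0|/(21\mu_0)\rceil$, whose independent sets are well-linked in $X$, in which each $S\subseteq T$ has rank at least $\min\{|S|,|T_0|\}/(21\mu)$.
\end{lemma}

\begin{proof}
A separation of order $t$ has a side with at most $3\mu t+4t\leq7\mu t$ terminals of $T$, and a side with at most $7\mu_0t$ terminals of $T_0$. So the sides containing less than a third of $T_0$ form a tangle of the stated order. Take its matroid. If the small side of a separation of order $t$ contains $S$, then $|S|\leq7\mu t$ or $\frac23|T_0|\leq7\mu t$.
\end{proof}

Given $j$ subsets of $T$, each of size at most $|T_0|$, we can therefore select a fraction $1/(21\mu j)$ of each, rounded down, so that the selected vertices are distinct and independent. To do so, treat the subsets in increasing order of size. We call this \emph{thinning}.

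\begin{proof}[Proof of Lemma \ref{coarse}]
Give a set $X\subseteq V(G)$ one terminal at the end of each edge leaving it, and one at each vertex of $X\cap Z$. Let $d(X)$ be the number of these terminals. Put $\beta:=q^{-25}$ and $\Phi(x):=x+\beta x\log x$, with $\Phi(0):=0$. Choose a partition of $V(G)$ into \emph{parts} with $d(X)\leq b$ that minimises $\sum\Phi(d(X))$. For a set $S$ of parts, let $\vol(S):=\sum_{X\in S}d(X)$, and let $e(S)$ count the edges between distinct parts of $S$. We need four facts.

\step{(P1) Each part is $(6/\beta)$-cohesive.}
Suppose a cut with $e<\beta t_1/6$ edges splits the $t$ terminals into $t_1\leq t_2$. Then $t_2+e\leq t$ and $t_1+e\leq0.6t$. Splitting the part changes the potential by at most $4e-0.7\beta t_1<0$.

\step{(P2) If $\vol(S)\leq b$ then $e(S)\leq q^{-24}\vol(S)$.}
Merging $S$ changes the potential by at most $\beta\vol(S)\log b-2e(S)$.

\step{(P3) If $\vol(S)\geq b/R$, then a linkage joins all vertices of the classes to terminals of parts in $S$, meeting $\bigcup S$ only in its last vertices.}
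Choose $Y\supseteq\bigcup S$ with $d(Y)$ least. For a part $X\notin S$ we have $d(X\setminus Y)+d(Y\setminus X)\leq d(X)+d(Y)$, and so $d(X\setminus Y)\leq d(X)$. If $d(Y)<b/(2R)$, then $Y$ and the sets $X\setminus Y$ would have smaller potential. So $d(Y)\geq b/(2R)$. Now suppose the classes are separated from $\bigcup S$ by a separation whose order $t$ is less than their total size. As $Z$ is well-linked, the side containing $\bigcup S$ has at most $t$ vertices of $Z$. This side has at most $4t<b/(2R)$ terminals, a contradiction. Menger's Theorem gives the linkage.

\step{(P4) Suppose each bipartition of $S$ crossed by $e$ edges has a side of volume at most $\mu e$, where $\mu\geq1$. Then $\bigcup S$, with the terminals of all its parts, is $(13\mu/\beta)$-cohesive.}
Given a cut with $e$ edges, move each part to the side with most of its terminals. By (P1), this moves at most $6e/\beta$ terminals and adds at most $6e/\beta$ cut edges.

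\medskip
Ignore parts with $d(X)=0$. A part is \emph{heavy} if $d(X)>b/R$, and \emph{light} otherwise. If there are more than $N$ heavy parts, one has at most $n/N$ vertices. Then (P1), (P3) and thinning give outcome (i). So assume there are at most $N$.

\step{Case 1: every set $S$ of light parts has $e(S)\leq\vol(S)/q$.}
Since $Z$ is well-linked and $b\leq w/2$, at least $d(X)/2$ edges leave each part $X$. Hence the light parts have total volume at most $3Nb$.

We grow a \emph{node} around each heavy part, in rounds. In each round, consider the unattached light parts $X$ that send at least $d(X)/4$ edges to the current nodes. At least $d(X)/8$ of these edges go to nodes that each receive at least $d(X)/(8N)$ of them. Distribute the volume of $X$ among those nodes in proportion to the edges. Each node receives at most eight times its own volume. By the rounding theorem of Lenstra, Shmoys and Tardos \cite{LST}, we can attach each such $X$ wholly to one of those nodes, exceeding each fractional load by at most $b/R$. So the volume of a node grows by a factor of at most $10$.

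A part that is not attached in a round sends at least $d(X)/4$ edges to parts that were unattached before it. So the unattached volume shrinks by a factor $8/q$. After $D:=\lceil a\rceil+1$ rounds it is at most $b$, and we stop.

Consider a bipartition of the parts of a node, crossed by $e$ edges. Let $s_j$ be the volume attached in the first $j$ rounds that lies on the side without the heavy part. Then $s_j-s_{j-1}\leq8N(e+s_{j-1})$, so $s_D\leq(9N)^De$. By (P4), each node is cohesive with parameter $13(9N)^D/\beta$.

Make two nodes adjacent if at least $b/N^2$ edges join them. At most $b$ edges join non-adjacent nodes. Delete any set of nodes of volume at most $w/10$. We claim that some remaining component contains more than half of $Z$. Otherwise, some union of components contains between $w/4$ and $3w/4$ vertices of $Z$. Then $w/4$ disjoint paths leave it, although at most $w/10+2b$ edges do.

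Let $\Gamma$ be the component containing most of $Z$ when nothing is deleted. Every tree-decomposition has a bag that is a balanced separator. By the claim, every tree-decomposition of $\Gamma$ has a bag of volume more than $w/10$.

Apply (P3) to the parts in $\Gamma$. For each class, some node receives a fraction $1/N$ of its paths, and we add those paths to that node. Use Lemma \ref{matroid} in each node, with its heavy part as $X_0$. Start with $b/(RN^2)$ edges for each edge of $\Gamma$, and thin these edge sets and the classes at each node in turn. Extend the selected vertices to a basis $Z_x$. The volume of $x$ is at most $10^D\cdot126|Z_x|/\beta\leq q^{26}|Z_x|$. Each edge set is thinned twice, so all losses are bounded by powers of $q$ depending only on $a$. Shrinking the links to a common size gives outcome (iii).

\step{Case 2: some set $S$ of light parts has $e(S)>\vol(S)/q$.}
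In this case every exponent written as $O(1)$ is absolute.

Call two parts of $S$ \emph{close} if more than $q^{-20}\min\{d(X),d(Y)\}$ edges join them. At most $\vol(S)/(2q)$ edges join close pairs. For otherwise, let each part that is the smaller member of a close pair choose one such partner. Some $Y$ is chosen by parts of total volume at least $d(Y)/(2q)$. Take some of them with total volume between $d(Y)/(2q)$ and $2d(Y)$. Together with $Y$, they violate (P2).

Delete the edges of close pairs, and keep a bipartite subgraph with half the remaining edges. Repeatedly split along any cut with fewer edges than $q^{-2}$ times the smaller volume. This deletes at most $q^{-2}\vol(S)\log(4n)\leq\vol(S)/(8q)$ edges. So we obtain a bipartite multigraph $F$, on a set $S'$ of parts, with no such cut and with at least $\vol(S')/(8q)$ edges. By (P2), $\vol(S')>b$. Hence each part has degree $f(X)\geq q^{-2}d(X)$ in $F$. The multiplicities in $F$ therefore satisfy $m_{XY}\leq\zeta\min\{f(X),f(Y)\}$, where $\zeta:=q^{-18}$.

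Colour the parts in $S'$ independently. Each of the colours $1,\dots,q,*$ has probability $q^{-3}$, and colour $0$ has the remaining probability. Let $\delta:=q^{-5}$. By Chernoff's bound, with high probability every part $X$ has $(1\pm\delta)pf(X)$ edges to each colour, where $p$ is the probability of that colour.

We show that each colour class expands. Let $M$ be the matrix $(m_{XY}/\sqrt{f(X)f(Y)})$, whose rows and columns are the two sides of $F$. It has norm $1$. By Cheeger's inequality, its second singular value is at most $1-q^{-4}/2$. Its rows and columns have squared length at most $\zeta$. Keep the rows of a given colour and scale them by $p^{-1/2}$. The columns now have squared length at most $\zeta/p$, and we do the same to them. By the matrix Bernstein inequality \cite{Tro}, each step moves the squared singular values by at most $\delta$, except with probability $2n\exp(-\Omega(\delta^2p^2/\zeta))=o(1/q)$. Normalising by the true degrees changes the singular values by a factor $1\pm2\delta$. So each colour class has conductance at least $q^{-5}$.

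Let $X_i$ be the union of the parts of colour $i$. By (P4) it is $q^{O(1)}$-cohesive. Any two colours are joined by $b/q^{O(1)}$ edges. Apply (P3) to $S'$ before colouring. By Markov's inequality, with probability $1-O(1/q)$ at least half the paths from every class end in colour $0$. Add these paths to $X_0$. Thinning in each $X_i$ in turn gives a thick model of $K_{q+1}$ as in (ii). Here Lemma \ref{matroid} is used with both pairs equal to $X_i$ and its terminals.

It remains to choose the subgraphs $Y$. For some $d$, the parts of colour $*$ with $d\leq d(Y)<2d$ number $m_0\geq b/(dq^8)$. Each has at least $d/q^6$ edges to every $X_i$. Let $Q$ be a sufficiently large fixed power of $q$, and let $u:=\lceil d/Q\rceil$. Greedily choose such parts, each with $u$ edges to every one of $X_1,\dots,X_q$, keeping the chosen ends in each $X_i$ distinct and independent. Stop when the number $t$ chosen satisfies $tu\geq b/Q$ or $t\geq m_0/2$.

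Suppose we get stuck earlier. Then for some $i$ there are $m_0/(2q)$ unchosen parts whose ends in $X_i$ each add at most $u-1\leq d/Q$ to the rank. Take $j$ of them with $b/(2q^9)\leq jd\leq b$. By submodularity, their ends in $X_i$ have rank at most $2b/Q$. By Lemma \ref{matroid} this rank is at least $b/q^{O(1)}$, with an exponent independent of $Q$. This is a contradiction.

Thus $b/q^{O(1)}\leq tu\leq3b/Q$. By matroid augmentation in each $X_i$, deleting at most $6b/Q$ edges from each link makes the link ends distinct from the chosen ends and independent together with them. Extend this set to a new basis $Z_i$. Finally, thin inside each chosen part using (P1), which divides $u$ by $q^{O(1)}$. If that would leave less than one edge, keep one edge to each $X_i$ instead. By (P1), the terminals of a part lie in one component, which we take as $Y$. Shrinking the links gives outcome (ii).
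\end{proof}

\section{Seams}

A \emph{box} in a seam is a pair of intervals, one on each side, together with the edges between them. It is itself a seam. Boxes are \emph{independent} if their intervals are disjoint on both sides. They form a \emph{chain} if, in addition, their orders on the two sides are equal or opposite. Routings of independent boxes can be drawn simultaneously, close to the boundaries of the half-planes.

\begin{proof}[Proof of Lemma \ref{seam}]
Say that $\theta\in(0,1]$ is \emph{attained} if, for some $J$, every seam of size $w$ realises a digit reversal of depth $J$ on $\Omega(w^{1-\theta})$ curves. A single curve shows that $1$ is attained. We show that if $\theta$ is attained then so is $\theta-c\theta^2$, for an absolute constant $c>0$. Hence arbitrarily small values are attained.

This implies the lemma. Let $\varepsilon/3$ be attained with depth $J_0$, and let $\ell:=w^{\varepsilon/(3J_0+3)}$. By deleting curves, a digit of size $d$ can be replaced by $\lfloor\log_\ell d\rfloor$ digits of size $\ell$. For large $w$ this gives at least $(1-2\varepsilon/3)(3J_0+3)/\varepsilon$ digits. Let $J$ be the ceiling of this number, and fix any further digits.

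So let $\theta$ be attained with depth $J$, and take a seam of large size $w$. Let $r:=\lceil\log^4w\rceil$, and cut each side into $r^2$ equal intervals. By Birkhoff's Theorem and the Erd\H{o}s--Szekeres Theorem, there is a chain of $r$ boxes with $w_1\geq w/\polylog w$ edges each, where $w_1$ is a power of $2$. Reflecting a half-plane preserves the set of digit reversals, so we may assume the chain is increasing. Let $\lambda$ be a power of $2$ within a factor $2$ of $w^{\theta/10}$.

Consider one of these boxes, read from either side as a permutation $\pi$ of $[w_1]$. For a power of two $u\leq w_1/\lambda$, divide $[w_1]$ into \emph{windows} of length $u$. Let $Y_i$ be the image of a uniformly random point of the $i$-th window, chosen independently, and put
\[V(u):=\sum_i\mathbb E\min\{|Y_i-Y_{i+1}|,\lambda u\}.\]

\step{Case 1: $V(u)>40w_1$ for every box, both sides, and every $u$.}
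We send $n:=w_1/\lambda^2$ curves through the first box, back through the second, forward through the third, and so on, turning by nested arcs. In each box we may use any $n$ edges, provided the curves enter in order.

Suppose the curves are coloured red and blue with at most $M$ colour changes, where $2\leq M\leq n$. We claim that they can leave the next box with at most $M/2$ changes. Let $M'$ be the largest power of $2$ that is at most $M/2$, and let $\lambda u=w_1/M'$. Cut the exit side into intervals of length $\lambda u$ with a random offset, and colour the intervals at random. This colours the edges, with at most $M'$ changes on the exit side.

Let $f_i$ be the proportion of pairs of edges, one from window $i$ and one from window $i+1$, that differ in colour. Then $\mathbb E\sum f_i=V(u)/(2\lambda u)>20M'$. There are $\lambda M'$ windows. So for some colouring, $19M'$ indices have $f_i\geq1/\lambda$. This gives $9M'$ disjoint pairs of consecutive windows, each pair containing at least $u/(2\lambda)\geq n/M$ edges of each colour. Divide the curves into at most $2M+1\leq8M'$ monochromatic runs of size at most $\lceil n/M\rceil$. Send the $j$-th run through edges of its own colour in the $j$-th pair. This proves the claim.

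Hence $\log n$ boxes sort any bisection of the curves into a first and a second half. Read backwards, the same claim shows that $\log n$ more boxes make the two halves alternate. Then short arcs between curves $2i-1$ and $2i$ form a perfect matching across the bisection.

Apply Theorem \ref{krv} twice in succession. This uses $T=O(\log^2n)$ layers of arcs, and fewer than $r$ boxes. Begin with one extra box, so that the curves finish on the right.

Following Valiant \cite{Val}, route a token from the $i$-th position at the far left to a uniformly random position between the two applications, and from there to the $i$-th position at the far right. In each half use the lazy walk conditioned on its ends. Each half-route is chosen with at most twice its probability under the unconditioned walk. So on average at most four tokens visit the ends of any given arc. Keep each token with probability $1/(16T)$, and discard those that visit the ends of the same arc as another kept token. In expectation $\Omega(n/T)$ tokens remain. They form a routing that realises the identity on $w^{1-\theta/5}/\polylog w$ curves, which is enough.

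\step{Case 2: $V(u)\leq40w_1$ for some box, side and $u$.}
We find long chains at an intermediate scale. Let $Y_i'$ be an independent copy of $Y_i$. By the triangle inequality, $\sum\mathbb E\min\{|Y_i-Y_i'|,\lambda u\}\leq4V(u)$. So we can fix the $Y_i$ so that this sum and the sum defining $V(u)$ are both at most $200w_1$. Then half the windows have half their images within $800u$ of their $Y_i$. Each of these ranges meets $O(1)$ others, because $\pi$ is injective. We thus obtain $n=\Omega(w_1/u)$ independent boxes with $u/2$ edges each. Their relative order is a permutation $\sigma$ of $[n]$ with
\[\sum_i\min\{|\sigma(i+1)-\sigma(i)|,\lambda\}\leq Kn,\]
where $K$ is an absolute integer constant.

Let $D:=\lambda^{1/(200K)}$, and ignore a final segment so that the number of terms is a multiple of $D^{100K}$. Let $V_j$ be the corresponding sum for the subsequence of every $D^j$-th value. Then $Kn\geq V_0\geq V_1\geq\cdots$. So $V_j-V_{j+1}\leq n/100$ for some $j<100K$.

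Put $t:=D^j$. Divide the sequence into \emph{pieces} of length $t$, and into \emph{groups} of $D$ pieces. At least half the groups contribute at most $10KDt$ to $V_0$ and at most $Dt/10$ to $V_j-V_{j+1}$. Consider such a group. No term in it is truncated, since $10KDt<\lambda$. By symmetry, suppose its net change is non-negative. Then the sequence of first values of its pieces has total descent at most $Dt/20$.

Call a piece \emph{tame} if it contributes at most $100Kt$ to $V_0$. At least $0.9D$ pieces are tame. Cut the range into \emph{bins} of length $100Kt$, and place each tame piece in the bin of its first value. Its values lie in that bin and the two neighbouring bins. So each bin gets at most $300K$ tame pieces, and at least $3D/(1000K)$ bins are occupied.

Call a bin \emph{spoiled} if some first value above it precedes a first value below it. By the bound on the descent, at most $D/(2000K)$ bins are spoiled. Among the occupied bins whose upper neighbour is not spoiled, take those in the most popular residue class modulo $3$, and take one tame piece from each. These pieces form an increasing chain of length $\Omega(D)$.

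The values of each such group span an interval of length at most $10KDt$, which meets $O(1)$ of the others. So we have $N=\Omega(w_1/(Dtu))$ independent boxes, each containing a chain of $\Omega(D)$ small boxes with at least $tu/2$ edges each.

Since $\theta$ is attained, each small box realises a digit reversal on $\Omega((tu)^{1-\theta})$ curves. Round the digit sizes down to powers of $2$, so that only $\polylog w$ different reversals occur. By the pigeonhole principle, $N/\polylog w$ of the large boxes realise one and the same digit reversal $\psi$, of depth $J+1$, on $D(tu)^{1-\theta}/\polylog w$ curves.

Regard these boxes as the edges of a new seam, and realise a digit reversal of depth $J$ in it. Replace each curve by a bundle of parallel curves. A bundle passes through an odd number of boxes, each applying the involution $\psi$. It makes an even number of turns, each applying the complete reversal, which commutes with $\psi$. So every bundle is permuted by $\psi$. We have realised a digit reversal of depth $2J+1$ on at least
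\[N^{1-\theta}D(tu)^{1-\theta}/\polylog w\geq w^{1-\theta}D^{\theta}/\polylog w\]
curves. As $D=\Omega(w^{\theta/(2000K)})$, we may take $c=1/(4000K)$.
\end{proof}

\section{Subgrids}

\begin{proof}[Proof of Lemma \ref{subgrid}]
(a) A subdivided grid in a square has \emph{tails} if its rows extend to the left and right sides of the square, and its columns extend to the top and bottom, by disjoint paths. We show by induction on $j$ that, for large $M$, a square of side $4M^{j+1}$ in which the given vertices have density at least $\delta$ contains a suitable grid with tails. The grid has side $t_j\leq M^j$, where $t_j=\Omega(M^j)$ and the implied constant depends only on $\delta$ and $j$. For $j=0$, take one vertex with straight tails.

For $j\geq1$, cut the square into $M^2$ equal subsquares. At least $\delta M^2/2$ of them have density at least $\delta/2$. A quarter of those have coordinates with the same parities, so that they are separated by rows and columns of other subsquares. Choose $\delta M/16$ columns with $\delta M/16$ of these subsquares in each, and apply induction to them.

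Between consecutive chosen columns there is a free corridor of width at least $4M^j$, with at most $M^j$ tails arriving on each side. Join these tails in order by disjoint paths. Within each chosen column, join the vertical tails of consecutive subsquares in order, and extend the outer tails straight to the sides. This completes the induction. Now take $j>1/\varepsilon$, take $M$ maximal with $4M^{j+1}\leq g$, and start with a square of density at least $\delta/4$.

(b) Give each vertex a potential in $\mathbb Z_2^J$ so as to maximise the number of edges whose label is the sum of the potentials of their ends. Call these edges \emph{good}. Adding a constant to the potentials on one side of a cut gains nothing, so a fraction $2^{-J}$ of every cut is good. Hence the good edges form a planar graph of treewidth $\Omega(g)$. By Theorem \ref{linear}, it has a grid minor of side $\Omega(g)$.

Each interior branch set has a vertex from which three internally disjoint paths leave in three of the four directions. A constant fraction of these vertices have the same potential. Apply (a), with $\varepsilon/2$, to their branch sets. In the resulting subdivided grid, use as vertices of degree $3$ only branch vertices whose coordinates are multiples of $20$. There is room around each of them to turn its three available directions into those required by a wall. All edges of this wall are good, and all its vertices of degree $3$ have the same potential. So the sums are zero.
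\end{proof}

We end by noting that some loss in Theorem \ref{main} is unavoidable. Take a cubic expander with $n$ vertices and girth $\Omega(\log n)$. Its treewidth $k$ is $\Theta(n)$, and it has $O(k/\log k)$ disjoint cycles. An $s$-thickening of an $m$-vertex graph has at least $ms^2$ disjoint cycles, so $ms=O(k/\log k)$. Our proof gives no useful rate for the $o(1)$ term, and we do not know whether the theorem holds with $ms\geq k/\polylog k$.

\end{document}
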